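\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsthm,geometry}
\usepackage[leqno]{amsmath}
\newtheorem{Def}{Definition}[section]
\newtheorem{prop}[Def]{Proposition}
\newtheorem{lem}[Def]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{korB}{Corollary B}
\newtheorem*{korC}{Corollary C}
\theoremstyle{definition}
\newtheorem{deff}[Def]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}_n}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\heat}{(\partial_t-\Delta)}

\title{Ricci flow with surgery on manifolds whose\\ scalar curvature dominates the Weyl curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In all sufficiently large dimensions $n$, we determine the closed manifolds that carry a metric whose scalar curvature dominates its Weyl curvature in a sharp sense. They are the boundaries of compact orbifolds built from handles of index less than $n/2$. Nothing is assumed about the Ricci tensor, and every conformally flat manifold of positive scalar curvature is covered. The proof is a Ricci flow with surgery along all cylinders $S^m\times\R^{n-m}$ with $m>n/2$. Its derivative estimates come from a function that is concave only thanks to the second Bianchi identity.
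\end{abstract}

\section*{Introduction}

Curvature conditions preserved by the Ricci flow are sought because they lead to classification theorems. If the flow becomes round, one obtains a sphere theorem \cite{H82,Hu,BW}. If it forms necks $S^{n-1}\times\R$, one obtains a connected sum decomposition \cite{H97,Pe,CTZ,Br}. The second approach has recently been completed for positive isotropic curvature in all dimensions by Brendle and Tsiamis \cite{BT}. The purpose of this paper is to treat a condition under which the singular set can have any dimension below $n/2$.
\medskip

Let $S$ be the scalar curvature and $W$ the Weyl curvature, with $|W|$ its Euclidean norm as an operator on $\Lambda^2$. In unpublished work, B\"ohm and Wilking proposed to study the flow under the condition $S>\sqrt{2(n-1)(n-2)}\,|W|$ and announced its invariance in large even dimensions. The condition belongs to their family of cones $|\Ric|^2\geq 2(m-1)|R|^2$, and its invariance rests on a sharp cubic inequality for Weyl tensors (see \cite[Conjecture A]{Po}). Beitz \cite{B1} observed that the second Bianchi identity allows one to weaken convexity in Hamilton's maximum principle \cite{H86}, and studied such cones from this point of view in \cite{B2}. We ask what a lower bound for $S$ in terms of $W$ says about the manifold.
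\medskip

For a trace-free symmetric endomorphism $h$, let $y(h)$ be the Weyl part of $h\wedge h$. By the Gauss equation, this is the Weyl curvature of a hypersurface with trace-free shape operator $h$. We measure Weyl tensors by the convex gauge
\[
N(W):=\inf\Big\{1.9\,|W_0|+\sum_a|h_a|^2\ \Big|\ W=W_0+\sum_a y(h_a)\Big\},
\]
which satisfies $\sqrt2\,|W|\le N(W)\le1.9\,|W|$. A \emph{handle of index $i$} is an orbifold $(D^i\times D^{n+1-i})/\Gamma$, where $\Gamma\subseteq O(i)\times O(n+1-i)$ is finite. A \emph{handlebody} is obtained from the empty set by attaching finitely many handles along $(S^{i-1}\times D^{n+1-i})/\Gamma$. Our main result is the following.

\begin{thmA}
There is $n_0$ such that, for a closed manifold or orbifold $M$ of dimension $n\geq n_0$, the following are equivalent.
\begin{enumerate}
\item[(i)] $M$ admits a metric with $S>(n-2)N(W)$.
\item[(ii)] $M$ is diffeomorphic to the boundary of a handlebody all of whose handles have index less than $n/2$.
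\end{enumerate}
In particular, (ii) holds if $M$ admits a metric with $S>2n|W|$.
\end{thmA}

The hypothesis can be put in a conformally invariant form.

\begin{korB}
Let $(M^n,g)$, $n\ge n_0$, be a closed manifold with Yamabe constant $\mathcal Y>0$. If $2n\|W\|_{L^{n/2}}\le\mathcal Y$, then (ii) holds. In particular, (ii) holds for every closed conformally flat manifold of positive scalar curvature and dimension $n\geq n_0$.
\end{korB}

\begin{korC}
If a closed manifold of dimension $n\geq n_0$ satisfies (i), then the subalgebra of $H^*(M;\mathbb Q)$ generated by the Pontryagin classes and all classes of degree at most $n/2$ vanishes in degrees $\geq n/2$.
\end{korC}

Thus $S^p\times T^q$ satisfies (i) exactly when $p>q$. For even $n$, the product metric on $S^{n/2}\times T^{n/2}$ has $S=(n-2)N(W)=\sqrt{2(n-1)(n-2)}\,|W|$. So the constant in (i) is optimal, and the constant $2n$ is optimal up to a factor of about $\sqrt2$. We do not prove the sharp statement for the Euclidean norm, and we do not compute $n_0$. Earlier results on conformally flat manifolds of positive scalar curvature include the vanishing theorems for homotopy and cohomology groups in \cite{SY,Na}. Corollary B may also be compared with the four-dimensional sphere theorem of \cite{CGY}, and Theorem A with Sha's theorem on $p$-convex domains \cite{Sha}.
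\medskip

The proof has three ingredients. First, we modify the B\"ohm--Wilking cones using $N$. This gives a family of invariant cones that leads from (i) to the round sphere and does not need the sharp cubic inequality. Second, the curvature is pinched into a region on which a certain function of degree $3/2$ is concave along tuples satisfying the second Bianchi identity. This gives derivative estimates in the manner of \cite{H82,HS}. Third, at prescribed times we cut holes into the cylindrical regions, using a version of Hamilton's bending \cite{H97} and a canonical sphere fibration similar to that of \cite{LL}. The strong maximum principle then keeps the curvature bounded. No noncollapsing theorem and no classification of ancient solutions is needed. For surgery near cylindrical singularities of mean curvature flow, see \cite{Sz}. The implication (ii)$\Rightarrow$(i) follows from Hoelzel's surgery theorem \cite{Ho}.
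\medskip

Chapter 1 collects algebraic facts. The cones are constructed in Chapter 2, and the derivative estimates are proved in Chapter 3. Chapter 4 describes a single surgery, and Chapter 5 contains the construction of the flow and the proofs of the results above.

\section{Preliminaries}

In this chapter we fix notation and estimate the reaction term of the Ricci flow. Throughout, $n$ is large. We use short-time existence, maximum principles and Shi's estimates on closed orbifolds, where they hold with the usual proofs (cf.\ \cite{KL}).

\subsection{Algebraic curvature tensors}

We regard elements of the space $\A$ of algebraic curvature tensors as operators on $\Lambda^2\R^n$, with $|R|^2=\tr R^2$. The unit sphere has curvature $I$, and $g$ denotes the identity of $\R^n$. For symmetric $a,b$ we set
\[
(a\wedge b)(x\wedge x')=\tfrac12(ax\wedge bx'+bx\wedge ax'),\qquad (\mathring Ra)_{ik}=\textstyle\sum_{j,l} R_{ijkl}a_{jl}.
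\]
Then $\la R,a\wedge b\ra=\frac12\la\mathring Ra,b\ra$ and $\la a\wedge a,b\wedge b\ra=\frac12(\la a,b\ra^2-\tr(abab))$. Hence $|\mathring Ra|\le\sqrt2\,|R||a|$, and
\begin{equation}\label{two}
|a\wedge a+b\wedge b|\le1\qquad\text{for orthonormal }a,b.
\end{equation}
With $\lambda=S/n$ and $E=\Ric-\lambda g$ we have
\[
R=\tfrac{\lambda}{n-1}I+\tfrac2{n-2}E\wedge g+W,\qquad |R|^2=\tfrac{n\lambda^2}{2(n-1)}+\tfrac{|E|^2}{n-2}+|W|^2 .
\]
Let $R_m$ be the curvature of $S^m\times\R^{n-m}$. A positive multiple of a rotation of $R_m$ is called an \emph{$m$-cylinder}.

Under the Ricci flow, $\nabla_tR=\Delta R+2Q(R)$, where $Q(R)=R^2+R^\#$ has components
\begin{equation}\label{Q}
Q(R)_{ijkl}=\textstyle\sum_{p,q}\big(\frac12R_{ijpq}R_{klpq}+R_{ipkq}R_{jplq}-R_{iplq}R_{jpkq}\big).
\end{equation}
Put $P(R)=\la Q(R),R\ra$. We recall from \cite[Section 2]{BW} that the polarization of $\la Q(R),R'\ra$ is symmetric in all three arguments, that $\Ric(Q(R))=\mathring R\,\Ric$, and that $Q$ maps Weyl tensors to Weyl tensors. Moreover, $R'=Q(R)$ reads
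\begin{equation}\label{ode}
\begin{gathered}
\lambda'=\lambda^2+\tfrac1n|E|^2,\qquad W'=Q(W)+\tfrac1{n-2}y(E),\\
\tfrac12(|E|^2)'=\tfrac{n-2}{n-1}\lambda|E|^2-\tfrac2{n-2}\tr E^3+2\la W,y(E)\ra .
\end{gathered}
\end{equation}
Formula \eqref{Q} gives, for symmetric $h$,
\begin{equation}\label{Qh}
Q(h\wedge h)=|h|^2\,h\wedge h+h^2\wedge h^2-2h^3\wedge h .
\end{equation}

\subsection{Two estimates for the reaction term}

\begin{lem}\label{eps}
If $h$ is symmetric and $|h|=1$, then $2\la Q(R),h\wedge h\ra=|\mathring Rh|^2+\epsilon$, where
\[
\epsilon\le|R|^2-\tfrac12\la\mathring Rh,h\ra^2\qquad\text{and}\qquad|\epsilon|\le4\|h\|_{op}^2|R|^2 .
\]
\end{lem}

\begin{proof}
In an eigenbasis of $h$, \eqref{Q} gives $\epsilon=\sum h_ih_j(\frac12R_{ijpq}^2-R_{ipjq}R_{jpiq})$. Both $\epsilon$ and $|R|^2$ split according to the multiset of indices. For distinct $i,j,p,q$ the contributions are as follows.
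\begin{itemize}
\item $x=R_{ijij}$ contributes $x^2$ to $|R|^2$ and $-(h_i-h_j)^2x^2\le0$ to $\epsilon$.
\item $x=R_{ijip}$ contributes $2x^2$ to $|R|^2$ and $-2(h_i-h_j)(h_i-h_p)x^2\le x^2$ to $\epsilon$.
\item $(x_1,x_2,x_3)=(R_{ijpq},R_{ipqj},R_{iqjp})$ has sum zero and contributes $2\Sigma$ to $|R|^2$, where $\Sigma=\sum x_a^2$. It contributes $2\sum\alpha_a(3x_a^2-\Sigma)$ to $\epsilon$, where $\alpha_1=h_ih_j+h_ph_q$, and so on. Here $|\alpha_a|\le\frac12$, and the numbers $3x_a^2-\Sigma$ lie in $[-\Sigma,\Sigma]$ and have sum zero. So this contribution is at most $2\Sigma$.
\end{itemize}
The first type contributes at least $\frac12\la\mathring Rh,h\ra^2$ to $|R|^2$. Both bounds follow.
\end{proof}

\begin{lem}\label{cubic}
We have $|P(R)|\le1.85\,|R|^3$. In particular, $|Q(R)|\le C|R|^2$ with an absolute constant $C$.
\end{lem}

\begin{proof}
The operator $a\mapsto\sum R_{ijkl}a_{jl}$ on all matrices has squared norm $4|R|^2$. It acts as $\mathring R$ on symmetric matrices and, by the first Bianchi identity, as $R$ on skew ones. With \eqref{Q} this gives $\tr\mathring R^2=3|R|^2$ and $P(R)=\frac32\tr R^3+\frac12\tr\mathring R^3$.

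Let $R$ maximize $P$ on the unit sphere, so that $Q(R)=\theta R$ with $\theta=P(R)$. Let $\lambda_1$ and $\mu$ be the largest eigenvalues of $R$ and $\mathring R$. Then $\theta\le\frac32(\lambda_1+\mu)$. Take an orthonormal eigenbasis $\omega_\alpha$ of $R$ in $\mathfrak{so}(n)$. Since $|[\omega_\alpha,\omega_1]|^2\le2$,
\[
\theta\lambda_1-\lambda_1^2=\tfrac12\sum\lambda_\alpha\lambda_\beta\la[\omega_\alpha,\omega_\beta],\omega_1\ra^2\le\tfrac12\sum\lambda_\alpha^2|[\omega_\alpha,\omega_1]|^2\le1-\lambda_1^2 .
\]
Lemma \ref{eps} gives $\theta\mu\le1+\mu^2/2$, and $\mu\le\sqrt2$. If $\theta\geq1.85$, it follows that $\lambda_1\le0.55$ and $\mu\le0.66$. Then $\theta\le1.82$, a contradiction. The last claim follows by polarization.
\end{proof}

\subsection{The tensors $y(h)$}

Let $h$ be trace-free with $|h|=1$. Write $h^2=\frac1ng+\tau h+\xi$ with $\xi\perp g,h$. Thus $\tau=\tau(h)=\tr h^3$ and $\tr h^4=\frac1n+\tau^2+|\xi|^2$. Put
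\[
Y(\tau):=\tfrac{n-2}{2(n-1)}-\tfrac n{2(n-2)}\tau^2,\qquad\Theta(\tau):=\tfrac{2(n-1)}n\sqrt{Y(\tau)} .
\]
From $y=y(h)=h\wedge h+\frac2{n-2}h^2\wedge g-\frac1{(n-1)(n-2)}I$ we find
\begin{equation}\label{y}
|y|^2=Y(\tau)-\tfrac n{2(n-2)}|\xi|^2,\qquad\mathring yh=2|y|^2h-\tfrac n{n-2}(\tau\xi+h\xi)^\perp,
\end{equation}
where $\perp$ denotes the component orthogonal to $g$ and $h$. Apply \eqref{ode} to $h\wedge h$, whose Ricci tensor is $-h^2$, and use \eqref{Qh}. This gives
\begin{equation}\label{Qy}
Q(y)=\big(h\wedge h+\tfrac{n-3}{n-2}h^2\wedge h^2-2h^3\wedge h\big)_W=\Theta(\tau)\sqrt{Y(\tau)}\,y+U,
\end{equation}
where $U=\big(\frac{n-3}{n-2}\xi\wedge\xi-\frac{2\tau}{n-2}h\wedge\xi-2(h\xi)\wedge h\big)_W$.

If $\xi=0$, then $h$ has two eigenvalues. If the positive one has multiplicity $m=n-k$, then $\tau=(k-m)/\sqrt{nmk}$, and $R_m$ is given up to rotation by
\begin{equation}\label{cyl}
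S=m(m-1),\qquad E=(m-1)\sqrt{mk/n}\;h,\qquad W=\tfrac{mk}n\,y(h).
\end{equation}

\section{Curvature conditions and ODE-invariance}

We now construct cones $\Omega_m$, $n/2<m\le n$, which the vector field $Q$ enters transversally except at the $m$-cylinders.

\subsection{A gauge on the space of Weyl tensors}

Put $K=1.9$. The unit ball of $N$ is the convex hull of the Euclidean ball of radius $1/K$ and the tensors $y(h)$ with $|h|=1$. For a small absolute constant $\eta>0$, we define
\[
\|W\|:=\max\big\{|W|,\ \tfrac{1-\eta}{\sqrt2}N(W)\big\}.
\]
By \eqref{y} we have $\|W\|\le\sqrt{Y(0)}\,N(W)$ for large $n$.

\begin{prop}\label{gauge}
Let $\eta$ be small, $n$ large and $\delta=\eta/40$. Let $\|W\|=1$, and let $e$ be trace-free with $|e|=1$. Then there are a Weyl tensor $Z$ with $\la Z,\cdot\ra\le\|\cdot\|$ and $\la Z,W\ra=1$, and a number $\tau$ with $Y(\tau)>0$, such that
\begin{enumerate}
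\item[(a)] $\la Q(W),Z\ra\le\Theta(\tau)$,
\item[(b)] $\la W,y(e)\ra$ and $\la Z,y(e)\ra$ are at most $\sqrt{Y(\tau)}-\delta|\tau(e)-\tau|$.
\end{enumerate}
If equality holds throughout, then $\xi(e)=0$, $\tau=\tau(e)$ and $W=y(e)/|y(e)|$.
\end{prop}

\begin{proof}
\emph{Case 1: $N(W)=\sqrt2/(1-\eta)$.} Put $W_1=W/N(W)$, and let $Z_1$ support the unit ball of $N$ at $W_1$ with $\la Z_1,W_1\ra=1$. Then $|Z_1|\le K$ and $\mathring Z_1\le2$. Since $K<2$, \eqref{two} shows that the eigenvalue $2$ of $\mathring Z_1$ is simple if it occurs. Hence
\[
W_1=c\,y(h)+(1-c)Z_1/K^2,\qquad c\in[0,1],\quad|h|=1,
\]
where $\mathring Z_1h=2h$ if $c>0$, and $|Z_1|=K$ if $c<1$. Put $t=\tr h^4$ and $\varkappa=1-2/K^2>0$. By \eqref{y},
\[
1-2|W_1|^2=A+O(1/n),\qquad A:=c^2t+(1-c^2)\varkappa .
\]
For $c>0$, \eqref{Qy} gives $\la Q(y(h)),Z_1\ra\le1+t-2t$, and Lemma \ref{eps} gives
\[
\la Q(Z_1),y(h)\ra\le2+\tfrac12\min\{K^2-2,\,4K^2\sqrt t\}.
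\]
Moreover $P(Z_1)\le1.85K^3$. Expanding the trilinear form, we obtain
\[
1-\la Q(W_1),Z_1\ra\geq B:=c^2t+2c(1-c)\max\{\tfrac\varkappa2,\varkappa-2\sqrt t\}+\tfrac1{38}(1-c)^2 .
\]
As functions of $(c,t)\in[0,1]^2$, both $A$ and $B$ vanish only at $(1,0)$, and $B/A\to1$ there. Since $|W|\le1$, we have $A\geq1.9\eta$. Hence $B\geq\frac43\eta$ if $\eta$ is small. So $Z=\frac{1-\eta}{\sqrt2}Z_1$ satisfies
\[
\la Q(W),Z\ra\le\sqrt2\,(1-\tfrac\eta3),\qquad\la Z,y(e)\ra\le\tfrac{1-\eta}{\sqrt2}.
\]
Also $\la W,y(e)\ra\le\sqrt{Y(\tau(e))}$. Take $\tau=\tau(e)$ if $\tau(e)^2\le\eta/10$, and $\tau=0$ otherwise. Then (b) holds, and (a) holds strictly.
\medskip

\emph{Case 2: $N(W)<\sqrt2/(1-\eta)$.} Then $|W|=1$, and we take $Z=W$. Let $\mu$ be the largest eigenvalue of $\mathring W$, and let $h$ be a unit eigenvector with $\la h,e\ra\geq0$. Put $y=y(h)$, $\xi=\xi(h)$ and $\tau=\tau(h)$. From $1=|W|^2\le N(W)\max\{\mu/2,1/K\}$ we get $\mu>\sqrt2(1-\eta)$.

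Write $W=ty+z$ with $z\perp y$, so that $t|y|^2=\mu/2$. Let $o(1)$ refer to $\eta\to0$ and $n\to\infty$. By \eqref{y}, the quantities $|z|$, $|\xi|$, $\|h\|_{op}$, $|y|^2-\frac12$ and $t-\sqrt2$ are all $o(1)$. Equations \eqref{y} and \eqref{Qy} and the identity $\la h,h\xi\ra=|\xi|^2$ now give
\[
|U|=o(|\xi|),\qquad|\mathring zh|=o(|\xi|),\qquad\la U,y\ra\le\big(\tfrac12-1+o(1)\big)|\xi|^2 .
\]
By Lemma \ref{eps}, $\la Q(z),y\ra=o(|\xi|^2+|z|^2)$. Therefore
\begin{align*}
P(W)&=t^3P(y)+3t^2\la U,z\ra+3t\la Q(z),y\ra+P(z)\\
&\le\Theta(\tau)\tfrac{\sqrt{Y(\tau)}}{|y|}(1-|z|^2)^{3/2}-\sqrt2\,|\xi|^2+o(|\xi|^2+|z|^2)\\
&=\Theta(\tau)-\tfrac1{\sqrt2}|\xi|^2-\tfrac3{\sqrt2}|z|^2+o(|\xi|^2+|z|^2).
\end{align*}
This proves (a), with equality only if $\xi=0$ and $z=0$.

Let $\psi$ be the angle between $e$ and $h$. By \eqref{two}, all other eigenvalues of $\mathring W$ are at most $2-\mu\le\mu/2$. Thus
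\[
\la W,y(e)\ra\le|y|(1-\tfrac12\sin^2\psi)\le\sqrt{Y(\tau)}-\tfrac14(|\xi|^2+\sin^2\psi).
\]
Expanding $\tr e^3$ about $h$ gives $|\tau(e)-\tau|\le7(|\xi|^2+\sin^2\psi)$. This proves (b), with equality only if $e=h$.
\end{proof}

\subsection{The cones}

We fix $\eta$, then a large $k_0\in\mathbb N+\frac12$, and then take $n$ large. For real $m\in[n/2,n]$ put $k=n-m$ and $l=m-k$. Let $\omega=\|W\|$ if $k>k_0$, and $\omega=|W|$ if $k\le k_0$. Set
\[
u=\tfrac{|E|^2}{n-2},\qquad v=2(m-1)\omega^2,\qquad\phi_m=\sqrt{\tfrac{nk}{n-1}}\,\lambda-\sqrt{lu+v}.
\]

\begin{deff}
We let $\Omega_m:=\{\lambda\geq0,\ \phi_m\geq0\}$ for $m\le n$, and $\Omega_m:=\{0\}$ for $m>n$.
\end{deff}

These are closed, convex, $O(n)$-invariant cones. If $\omega=|W|$, then
\begin{equation}\label{BWcone}
\tfrac{nk}{n-1}\lambda^2-lu-v=|\Ric|^2-2(m-1)|R|^2,
\end{equation}
so for $k\le k_0$ they are the cones of B\"ohm and Wilking. For $k=k_0$, everything in this chapter holds with either choice of $\omega$.

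By \eqref{y} and \eqref{cyl}, we have $\|W\|=|W|$ near $R_m$ if $m>n/2$ is an integer with $n-m\geq k_0-1$. Moreover, $R_{m+1}$ is a positive multiple of an average of rotations of $R_m$. With \eqref{BWcone} and compactness we conclude that, for integers $n/2<m<n$,
\begin{equation}\label{ball}
\text{a fixed neighbourhood of $R_{m+1}$ lies in $\Omega_c$ for all }c\in[\tfrac n2,m+\tfrac12].
\end{equation}

\begin{prop}\label{ODE}
Let $n/2<m<n$ and $0\neq R\in\partial\Omega_m$. Near $R$ there is a smooth concave function $\psi\geq\phi_m$ with $\psi(R)=0$ and $d\psi(Q(R))\geq0$. The inequality is strict unless $m$ is an integer and $R$ is an $m$-cylinder.
\end{prop}

\begin{proof}
\emph{The case $\omega=\|W\|$, $k\geq k_0$.} Write $E=xe$ with $x\ge0$ and $|e|=1$. Take $Z$ and $\tau$ from Proposition \ref{gauge}, applied to $W/\omega$, or $Z=0$ if $W=0$. Define $\psi$ by replacing $\|\cdot\|$ with $\la Z,\cdot\ra$ in $\phi_m$. On the boundary we have $\frac{nk}{n-1}\lambda^2=lu+v$. Using this and \eqref{ode}, we find that $d\psi(Q(R))$ is a positive multiple of
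\[
D=\lambda\Big(\frac{au}{n-1}+v\Big)+\frac{2lxu}{n-2}\tau(e)-2u\la lW+(m-1)\omega Z,y(e)\ra-2(m-1)\omega\la Q(W),Z\ra,
\]
where $a=l+k(n-2)$. Put $b=l+m-1$. The boundary relation also gives $\frac{lx}{n-2}\le2\sqrt k\,\lambda$.

If $\delta b\omega\le\frac{lx}{n-2}$, then $\omega=O(n^{-1/2})\lambda$, and
\[
D\geq\lambda u\big(\tfrac k2-4\sqrt k-\tfrac4\delta\sqrt k\big)+v(\lambda-2\omega)>0
\]
because $k_0$ and $n$ are large. Otherwise, Proposition \ref{gauge} allows us to replace $\tau(e)$ by $\tau$:
\[
D\geq\lambda\Big(\frac{au}{n-1}+v\Big)+\frac{2lxu}{n-2}\tau-2\omega\sqrt{Y(\tau)}\Big(bu+\frac{n-1}nv\Big).
\]
We have $\frac{n(n-1)}{(n-2)^2}\tau^2+\frac{2(n-1)}{n-2}Y(\tau)=1$. By the Cauchy--Schwarz inequality, it therefore suffices to show that
\[
F:=(lu+v)\big(au+(n-1)v\big)^2-4k(n-2)l^2u^3-\frac{k(n-2)}{n(m-1)}\,v\big(nbu+(n-1)v\big)^2
\]
is nonnegative. Using $k(n-2)=n(m-1)-l(n-1)=n(k-1)+l$ and comparing the four coefficients, one finds
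\[
F=l\,\big(n(k-1)u-(n-1)v\big)^2\Big(u+\frac{n-1}{n(m-1)}v\Big)\geq0 .
\]
Suppose that $D=0$. Then $(n-1)v=n(k-1)u$, and equality in the Cauchy--Schwarz inequality gives $\tau=-l/\sqrt{nmk}$. By the equality case of Proposition \ref{gauge}, $e$ has two eigenvalues, the positive one has multiplicity $m$, and $W$ is a positive multiple of $y(e)$. The ratios $\lambda:x:\omega$ are those of \eqref{cyl}. So $R$ is an $m$-cylinder.
\medskip

\emph{The case $\omega=|W|$, $k\le k_0$.} Take $\psi=\phi_m$. Scale $R$ so that $\rho:=\Ric/(m-1)$ has trace $m$. Put
\[
\Pi=\rho\wedge\rho,\quad X=R-\Pi,\quad d=\rho^2-\rho,\quad p=|\rho|^2,\quad s=m-p=-\tr d,\quad t=\la\rho,d\ra .
\]
Then $\Ric(X)=d$. By \eqref{BWcone}, $d\psi(Q(R))$ is a positive multiple of $D=(m-1)\la R,\Pi\ra-P(R)$. By \eqref{Qh}, $Q(\Pi)=(p-1)\Pi+V$ with $V=d\wedge d-2(\rho d)\wedge\rho$. In an eigenbasis of $\rho$ one computes
\[
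2|\Pi|^2=p(p-1)-2t-|d|^2,\qquad\la V,\Pi\ra=\tfrac12t^2-(p-1)(t+|d|^2)+\tr\big(d^2(\rho+\tfrac12\rho^2)\big).
\]
The boundary relation $2|R|^2=(m-1)p$ becomes $2\la X,\Pi\ra+|X|^2=\frac12ps+t+\frac12|d|^2$. With $\kappa=m-1-\frac32s$ we obtain
\begin{align*}
D&=s|\Pi|^2-2\kappa\la X,\Pi\ra-\la V,\Pi\ra-3\la V,X\ra-3\la Q(X),\Pi\ra-P(X)\\
&=\kappa|X|^2+\tfrac\kappa2|d|^2+\tfrac p4s^2-\tfrac12t(s+t)-\tr\big(d^2(\rho+\tfrac12\rho^2)\big)\\
&\qquad-3\la V,X\ra-3\la Q(X),\Pi\ra-P(X).
\end{align*}
Write $\rho=\frac mng+\rho_0$, and let $C$ denote constants depending only on $k_0$. The boundary relation gives $|\rho_0|\le C$ and $|W|\le C\sqrt n$. Hence $|d|,|s|\le C$ and $|X|\le C\sqrt n$. Furthermore,
\begin{gather*}
t=-\tfrac mns+\la\rho_0,d\ra,\qquad\la V,X\ra=\tfrac12\la\mathring Xd,d\ra-\la\tfrac mnd+\mathring X\rho_0,\rho d\ra,\\
\la Q(X),\Pi\ra=\tfrac{m^2}{2n^2}|d|^2+\tfrac mn\la\mathring Xd,\rho_0\ra+\la Q(X),\rho_0\wedge\rho_0\ra .
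\end{gather*}
By Lemma \ref{cubic}, all terms of $D$ after the first three are bounded by $C\sqrt n\,(|X|^2+|d|^2+s^2)$. So $D\geq\frac n5(|X|^2+|d|^2+s^2)$ for large $n$. If $D=0$, then $\rho$ is a projection of rank $m$ and $R=\rho\wedge\rho$.
\end{proof}

\begin{lem}\label{touch}
Let $n/2<m\le n$. Consider a Ricci flow on $O\times(-T,0]$, with $O$ connected, such that $S>0$ and $R\in\Omega_m$. If $R(x,0)\in\partial\Omega_m$ for some $x$, then $m$ is an integer, $\nabla R\equiv0$, and $R$ is an $m$-cylinder everywhere.
\end{lem}

\begin{proof}
For $m=n$ this is Schur's lemma, so let $m<n$. At a point where $R\in\partial\Omega_m$, evaluate $\psi(R)$ in a frame that is parallel in time and along radial geodesics. This function has a backward local minimum. By concavity, $0\geq\heat\psi\geq2d\psi(Q(R))$. So $R$ is an $m$-cylinder at this point.

Near an $m$-cylinder, $\phi_m$ is smooth. Since $d\phi_m(Q)\geq0$ on its zero set, we have locally
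\[
\heat\phi_m\geq-C\phi_m-\textstyle\sum_i\Hess\,\phi_m(\nabla_iR,\nabla_iR).
\]
By the strong maximum principle, $\phi_m$ and the Hessian term vanish in a backward neighbourhood, and hence on all of $O\times(-T,0]$. It follows that $\nabla R=\alpha\otimes R$ for a one-form $\alpha$. Choose a plane tangent to the spherical factor on which $\alpha$ vanishes. The second Bianchi identity for this plane gives $\alpha=0$.
\end{proof}

\section{Derivative estimates from Bianchi-concavity}

A scale-invariant bound for $\nabla R$ requires a supersolution of degree $3/2$ in the curvature. Such a function is not concave. As in \cite{B1,B2}, however, its Hessian only needs to have a sign on tuples that satisfy the second Bianchi identity. Put $\tilde S=S+1$ and
\[
G:=\tilde S^{3/2}-\tilde S^{-1/2}\big(\tfrac45n|E|^2+|W|^2\big),\qquad u_j:=|\nabla^jR|^2\,\tilde S^{-2-j}.
\]

\begin{prop}\label{deriv}
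Consider Ricci flows on closed orbifolds with $R\in\Omega_c$ for some $c\in(n/2,n)$. If $A_1$, then $C_1$, and then $A_2$ are chosen large enough, the system of inequalities
\begin{equation}\label{est}
\sqrt n\,|E|\le1.1\,\tilde S,\qquad|\nabla R|\le A_1G,\qquad u_2+C_1u_1\le A_2
\end{equation}
is preserved. Under \eqref{est} there is a constant $A$ such that
\begin{equation}\label{A}
|\nabla R|\le AS^{3/2}\quad\text{and}\quad|\nabla_tR|\le AS^2\qquad\text{wherever }S\geq1 .
\end{equation}
\end{prop}

\begin{proof}
Here $o(1)$ refers to $n\to\infty$, while $C$ and $c_1>0$ may depend on $n$. On $\Omega_c$ we have $\sqrt2\,|W|\le(1+o(1))\lambda$.

The first inequality defines a convex set. Put $\tilde\lambda=\tilde S/n$. On the boundary of this set, \eqref{ode} gives
\[
\frac{|E|'}{|E|}\le2\lambda+o(1)\tilde\lambda,\qquad\frac{\tilde\lambda'}{\tilde\lambda}=\frac{\lambda^2}{\tilde\lambda}+1.21\,\tilde\lambda\geq2\lambda+0.21\,\tilde\lambda .
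\]
So the inequality is preserved. It implies $|R|\le C\tilde S$ and $\tilde S^{3/2}/40\le G\le\tilde S^{3/2}$.

Put $T=\nabla E-\frac1{2\tilde S}\nabla S\otimes E$ and $T'=\nabla W-\frac1{2\tilde S}\nabla S\otimes W$. Completing squares, we get
\[
-\tilde S^{1/2}\textstyle\sum_i\Hess\,G(\nabla_iR,\nabla_iR)\geq-\frac34|\nabla S|^2+\frac85n|T|^2+2|T'|^2 .
\]
By the contracted second Bianchi identity, $\operatorname{div}E=\frac{n-2}{2n}\nabla S$. Since $|E|/\tilde S=o(1)$, the corresponding trace of $T$ has length at least $(\frac12-o(1))|\nabla S|$. The squared length of this trace is at most $\frac{n+1}2|T|^2$. Hence $\frac85n|T|^2\geq(\frac45-o(1))|\nabla S|^2$. As $\frac45>\frac34$, we arrive at
\[
\heat G\geq c_1\tilde S^{-1/2}|\nabla R|^2-C\tilde S^{5/2}.
\]
Where $\nabla R\neq0$, we also have $\heat|\nabla R|\le C\tilde S|\nabla R|$. At a new maximum of $|\nabla R|/G$, these two inequalities give $|\nabla R|^2\le C\tilde S^3$. So the second inequality is preserved if $A_1$ is large.

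Finally, the standard evolution inequalities for $|\nabla R|^2$ and $|\nabla^2R|^2$, together with $\heat\tilde S\geq0$ and the bound just proved, give
\[
\heat u_1\le\tilde S(C-u_2),\qquad\heat u_2\le C\tilde S(u_2+1),
\]
where $C$ now depends on $A_1$. For $C_1\geq C+1$ we get $\heat(u_2+C_1u_1)\le\tilde S(C'-u_2)$. Since $u_1$ is bounded, the third inequality is preserved if $A_2$ is large. Estimate \eqref{A} follows from $\nabla_tR=\Delta R+2Q(R)$.
\end{proof}

\section{Surgery on cylindrical regions}

In this chapter we show how to cut a hole into a nearly cylindrical region. The region is allowed to be collapsed and to have orbifold singularities. We call an orbifold \emph{fillable} if it satisfies (ii) of Theorem A. The empty orbifold is fillable.

\begin{deff}
Let $m>n/2$ be an integer and $S(x)=m(m-1)r^{-2}$. The point $x$ is \emph{$\varepsilon$-cylindrical of type $m$} if the following holds on $B(x,1/\varepsilon)$ after rescaling to $r=1$: the curvature is $\varepsilon$-close to a rotation of $R_m$, and $|\nabla^jR|\le\varepsilon$ for $1\le j\le1/\varepsilon$.
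\end{deff}

\begin{prop}\label{surgery}
There are $\varepsilon$, $L$ and $A_0$, depending only on $n$, with the following property. Let $x$ be an $\varepsilon$-cylindrical point of a closed Riemannian orbifold $M$. Then $S/S(x)\in[\frac12,2]$ on $B(x,Lr)$. One can replace a compact region $\mathcal P\subseteq B(x,Lr)$ containing $x$ by a compact region $\hat{\mathcal P}$ of \emph{new points}, and obtain a closed Riemannian orbifold $\hat M$ such that:
\begin{enumerate}
\item[1.)] If $\hat M$ is fillable, then so is $M$.
\item[2.)] If $R$ lies in the interior of some $\Omega_c$ on $\mathcal P$, then the same holds on $\hat{\mathcal P}$.
\item[3.)] On $\hat{\mathcal P}$ we have $\min_{\mathcal P}S\le S\le3S(x)$, $\sqrt n\,|E|\le1.1\,S$, $|\nabla R|^2\le A_0S^3$ and $|\nabla^2R|^2\le A_0S^4$.
\item[4.)] Every new point lies on a path in $\hat{\mathcal P}$ of length at most $4r$ along which $\max S/\min S\geq1+1/n$.
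\end{enumerate}
\end{prop}

\begin{proof}
It suffices to consider a sequence of $\varepsilon_\nu$-cylindrical points $x_\nu\in M_\nu$ of a fixed type $m=n-k$, with $r=1$ and $\varepsilon_\nu\to0$. We must perform the surgery along a subsequence, with $L$ independent of $\nu$ and with $A_0=A_0(n)$. Steps 1 and 2 apply to arbitrary sequences of base points in $B(x_\nu,1/(2\varepsilon_\nu))$, so they hold uniformly on these balls.
\medskip

\emph{Step 1: charts.} Put $\mathcal Z=S^m\times\R^k$. By a \emph{chart} we mean a sequence of orbifold local diffeomorphisms $\Phi_\nu:O\to M_\nu$, with $O\subseteq\mathcal Z$ open, whose pulled back metrics converge smoothly to the metric of $\mathcal Z$. Exponential maps in frames adapted to $R$ give charts on balls of radius $3$.

Let $\Phi_\nu$ and $\Phi_\nu'$ be charts on $O$ and $O'$, and let $\Psi_\nu$ be germs with $\Phi_\nu'\Psi_\nu=\Phi_\nu$ at convergent base points. These germs preserve the pulled back metrics and Ricci tensors. So their $1$-jets subconverge to that of an isometry $\Psi$ of $\mathcal Z$. Lifting paths and homotopies, we see that
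\begin{itemize}
\item[$(*)$] $\Psi_\nu$ extends to any simply connected domain $O''\Subset O\cap\Psi^{-1}(O')$ containing the base point, and converges smoothly to $\Psi$ there.
\end{itemize}
Now take exponential charts at the two ends of a geodesic of length $\pi$ in a spherical direction, with frames related by parallel transport. They cover the products of two slightly enlarged hemispheres with a ball $B^k$ of radius $\frac12$. The overlap is simply connected, since $m\geq3$. By $(*)$ there is a transition map on the overlap that converges to the identity. Interpolating between it and the identity, we obtain a chart on $S^m\times B^k$ through any given base point.
\medskip

\emph{Step 2: a canonical sphere bundle.} For a map $\iota:S^m\to S^m\times B^k$, let $T(\iota)$ be its tension field with respect to the round metric and $\Phi_\nu^*g_\nu$. Let $\Pi_\iota$ be the spectral projection of its Jacobi operator for the interval $(-\frac12,\frac12)$. Consider the equation
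\[
T(\iota)=\Pi_\iota T(\iota).
\]
For the limit metric, it is solved by the maps $\theta\mapsto(a\theta,b)$ with $a\in O(m+1)$. Since $m\geq3$, the kernel of their Jacobi operator consists of the Killing fields of $S^m$ and the constant normal fields, and there is no other spectrum in $(-1,1)$. This kernel is the tangent space of the family. By the implicit function theorem in H\"older spaces and elliptic regularity, the solutions near this family form a manifold that converges smoothly to it, after shrinking $B^k$.

The group $O(m+1)$ acts on the solutions by precomposition. Choose a section $b\mapsto\iota_b$ of the quotient map, and compose $\Phi_\nu$ with $(\theta,b)\mapsto\iota_b(\theta)$. In the resulting chart, the solutions are exactly the maps $\theta\mapsto(a\theta,b)$.

The equation is invariant under isometries. So by $(*)$, after shrinking $B^k$ once more, every transition germ between two such charts extends along the whole sphere and has the form $(\theta,b)\mapsto(a(b)\theta,\Psi(b))$ with $a(b)\in O(m+1)$. These transitions define a $k$-dimensional, possibly ineffective, orbifold $B_\nu$ and a Euclidean orbifold bundle $\mathcal E\to B_\nu$ of rank $m+1$. The union of the images of the charts is the sphere bundle $S(\mathcal E)$.

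Lift tangent vectors of $B_\nu$ orthogonally to the fibres. Averaging the squared lengths of the lifts over the fibres gives a metric on $B_\nu$. Projecting their vertical parts in $L^2$ onto the Killing fields gives a metric connection $D$ on $\mathcal E$. Both are independent of the chart, and in each chart they converge smoothly to the flat ones.
\medskip

\emph{Step 3: the cut.} Let $b_\nu\in B_\nu$ be the image of $x_\nu$, and let $d$ be the distance from $b_\nu$. A subsequence of $(B_\nu,b_\nu)$ converges to a complete Alexandrov space of nonnegative curvature \cite{BGP}. If this space is compact, then $B_\nu$ is closed and has bounded diameter. In this case we put $V=B_\nu$ and delete the component $\mathcal P=S(\mathcal E)$ of $M_\nu$.

Otherwise, the limit has a nontrivial asymptotic cone. Fix a small $\delta>0$. If $\ell$ and then $\nu$ are large, every $b$ with $\ell\le d(b)\le3\ell$ therefore has points $b_\pm$ within distance $\ell$ such that $\pm(d(b_\pm)-d(b))\geq(1-\delta^4)\ell$. The metric pulled back by $\exp_b$ converges to the Euclidean one. So the triangle inequality yields a unit vector $z_0$ with
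\[
|d(\exp_bz)-d(b)-\la z,z_0\ra|\le|z|^2/\ell+C\delta^2\ell\qquad\text{for }|z|\le\ell .
\]
Let $\bar d(b)$ be the average of $d\circ\exp_b$ against a radial bump function of radius $\delta\ell$. In exponential charts, this operation converges to a Euclidean convolution. So $\bar d$ is smooth, and on the annulus above we have $|\nabla\bar d|=1+O(\delta)$ and $|\nabla^j\bar d|=O((\delta\ell)^{1-j})$ for $j\geq2$. Take $\ell\geq\delta^{-2}$, and put
\[
s=2\ell-\bar d,\qquad V=\{s\geq0\},\qquad\Sigma=\partial V,\qquad\mathcal P=S(\mathcal E)|_V .
\]
Use the gradient lines of $s$ and parallel transport to identify the part of $M_\nu$ over $\{|s|\le3\}$ with $[-3,3]\times S(\mathcal E)|_\Sigma$. For a positive function $w(s)$, consider the connection metric
\[
g_w=ds^2+g_\Sigma+w(s)^2|D\theta|^2 .
\]
Then $g=g_\nu$ is $O(\delta)$-close to $g_1$ in $C^4$. In suitable local coordinates, $g_\Sigma$ and $D$ are $O(\delta)$-close to flat in $C^4$.
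\medskip

\emph{Step 4: the cap.} Fix a smooth nondecreasing function $\beta$ with $\beta=0$ for $s\le0$, $\beta>0$ for $s>0$ and $\beta=1$ for $s\geq\frac12$. Solve
\[
w''=-\beta\,\frac{1-w'^2}w,\qquad w=1\ \text{ for }s\le0 .
\]
On $[0,\frac12]$ we have $w\geq\frac34$ and $-1<w'\le0$. The function $a=(1-w'^2)/w^2$ satisfies $a'=2a(\beta-1)w'/w$. So $1\le a\le\frac{16}9$, and $a$ is constant for $s\geq\frac12$. Hence $ds^2+w^2g_{S^m}$ closes up as a round cap at some $s_1<3$. Its product with $\R^{k-1}$ has curvature
\begin{equation}\label{cap}
a\big((1-\beta)R_m+\beta R_{m+1}\big).
\end{equation}
For a small $s_0>0$, choose a cutoff $\chi(s)$ that equals $1$ for $s\le s_0/2$ and $0$ for $s\geq s_0$. Let $\hat{\mathcal P}$ be the disc bundle of $\mathcal E|_\Sigma$, parametrized by $0\le s\le s_1$, with the metric
\[
\hat g=g_w+\chi\,(g-g_1).
\]
This metric is smooth and extends $g$ smoothly across $s=0$. As $\delta\to0$, it converges locally in $C^4$ to the model with curvature \eqref{cap}.

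For $0<s\le s_0/2$ we have $\hat g-g=(w^2-1)|D\theta|^2$. Here $|w-1|+|w'|=O(s\beta)$ and $w''=-\beta(1+O(s))$. So in corresponding orthonormal frames,
\[
\hat R=R+\beta\big(R_{m+1}-R_m+O(s_0+\delta)\big)=(1-\beta)R+\beta\big(R_{m+1}+O(s_0+\delta)\big).
\]
For $s\geq s_0/2$, the function $\beta$ is bounded below. So \eqref{cap} gives, up to rotations,
\[
\hat R=a(1-\beta)R(x_\nu)+a\beta\big(R_{m+1}+o(1)\big)\qquad\text{as }\delta\to0 .
\]
Choose $s_0$ and then $\delta$ small. If a tensor close to $R_m$ lies in $\Omega_c$, then $c\le m+\frac12$ by \eqref{BWcone}. Hence 2.) follows from \eqref{ball} and convexity. The same two formulas give the lower bound for $S$. The rest of 3.) follows from the convergence to the model and from \eqref{cyl}. For 4.), use the radial segments, along which $S$ grows from about $m(m-1)$ to about $a\,m(m+1)$.
\medskip

\emph{Step 5: the topology.} Suppose that $\hat M=\partial\hat H$. Glue the disc bundle of $\mathcal E|_V$ to $\hat H$ along $\hat{\mathcal P}$. The result has boundary $M$. The frame bundle of $TV\oplus\mathcal E$ is a manifold, on which $O(k)\times O(m+1)$ acts with finite stabilizers. By equivariant Morse theory \cite{Wa}, $V$ is obtained from a collar of $\Sigma$ by attaching pieces $(D^i\times D^{k-i})/\Gamma$. Over such a piece, the disc bundle is a handle of index $i\le k<n/2$. This proves 1.), also when $\Sigma$ is empty.
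\end{proof}

\section{The Ricci flow with surgery}

We now define the flow and show that its curvature stays bounded. Theorem A will then follow from finite-time extinction.

\subsection{The definition of the flow}

Let $(M,g)$ satisfy $S>(n-2)N(W)$. Since $\|W\|\le\sqrt{Y(0)}\,N(W)$, we have $\phi_{n/2}>0$. By compactness, $R$ lies in the interior of $\Omega_{c_0}$ for some non-integer $c_0$ slightly larger than $n/2$. Scale $g$ so that $S\le1$ and $\sqrt n\,|E|\le1$. Choose the constants in \eqref{est} so large that \eqref{est} holds initially, and holds at new points by 3.) of Proposition \ref{surgery}.

Put $\sigma_i=100^i$ and fix an integer $J$. We run the Ricci flow and interrupt it as follows. For each $1\le i\le J$ and each positive time in $\sigma_i^{-1}\mathbb N$, we choose a maximal family of $\varepsilon$-cylindrical points with $S\in[\sigma_i/20,\sigma_i/10]$ whose balls $B(x,Lr)$ are pairwise disjoint. We apply Proposition \ref{surgery} to each of them, and call these the \emph{surgeries of level $i$}. Each family is finite.

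The points removed or created at level $i$ satisfy
\begin{equation}\label{range}
\tfrac1{40}\sigma_i\le S\le\tfrac3{10}\sigma_i .
\end{equation}
So different levels do not interfere. By Lemma \ref{touch} and Propositions \ref{deriv} and \ref{surgery}, as long as the flow exists, $R$ stays in the interior of $\Omega_{c_0}$, and \eqref{A} holds with $A$ independent of $J$.

\subsection{Improvement of the pinching}

\begin{lem}\label{step}
There is $\gamma>0$, independent of $J$, with the following property. Let $1\le i\le J$, $c_0\le c\le n$ and $c\le c'\le c+\gamma$. Suppose that up to time $t_0$ we have $R\in\Omega_c$ wherever $S\geq\sigma_{i-1}$. Then $R$ lies in the interior of $\Omega_{c'}$ at every point $(x,t_0)$ with $S=\sigma_i$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples, with base points $x_\nu$, such that $c_\nu$ and $c_\nu'$ converge to the same number $m$. Rescale them so that $\sigma_i=1$ and $t_0=0$. We may assume that all $\Omega_{c_\nu'}$ are defined with the same choice of $\omega$, and we form $\Omega_m$ with this choice. Since $|W|\le\|W\|$, all limits of curvature tensors at points with $S\geq\frac1{100}$ lie in $\Omega_m$. The limits of $R(x_\nu,0)$ lie in $\partial\Omega_m$.

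The surgery times of level $i$ are now spaced one apart, and we may assume that they converge. New points of other levels, and points of the initial slice, have $S\notin(\frac1{100},2]$.

Consider points $(z_\nu,t_\nu)$ with $S\in[\frac1{25},\frac{11}{10}]$. By \eqref{A}, there is a uniform $r_0>0$ such that $S$ changes by at most $10\%$ when we follow $B_{t_\nu}(z_\nu,r_0)$ backward for the time $r_0^2$, as long as no new point of level $i$ is met. Suppose that none is met, and that $R(z_\nu,t_\nu)$ approaches $\partial\Omega_m$. Pull back by the exponential map, and use Shi's estimates to pass to a limit flow. Lemma \ref{touch} then yields:
\begin{itemize}
\item[$(**)$] $m$ is an integer, and on the backward neighbourhood of radius $r_0/2$ the curvature approaches that of a shrinking $m$-cylinder, while all its spatial derivatives tend to zero.
\end{itemize}
The same holds for any smaller radius.

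Call $T>0$ \emph{good} if, for every $\Lambda$ and all large $\nu$, the ball $B_0(x_\nu,\Lambda)$ can be followed back to time $-T$ without meeting a new point, and the convergence in $(**)$ holds on $B_0(x_\nu,\Lambda)\times[-T,0]$ with $1/S\to1+2|t|/m$. New points of level $i$ have $S\le\frac3{10}$. So we can apply $(**)$ along chains of balls starting at $x_\nu$, and small $T$ are good.

We claim that all $T<19m/2$ are good. Otherwise, let $T<19m/2$ be the supremum of the good numbers. Suppose first that surgery times $\theta_\nu$ of level $i$ converge to $-T$. The balls $B_0(x_\nu,\Lambda)$ can be followed back to the slice just after the surgeries at time $\theta_\nu$. By the bound on $\nabla_tR$, the function $S$ converges to a constant on them in that slice. Distances on these sets change by a bounded factor, and $\Lambda$ is arbitrary. So by 4.) of Proposition \ref{surgery}, they contain no new point for large $\nu$.

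Thus, whether or not such $\theta_\nu$ exist, no new point is met at times near $-T$. Applying $(**)$ at a time slightly later than $-T$ gives a good number larger than $T$. This proves the claim.

The limiting scalar curvature lies in $(\frac1{20},\frac1{10})$ during a time interval of length $5m$. This interval contains a limit of surgery times $\theta_\nu$ of level $i$. For large $\nu$, the point $x_\nu$ is $\varepsilon$-cylindrical just before the surgeries at time $\theta_\nu$. By maximality, some region was removed at this time within a bounded distance of $x_\nu$. This contradicts the claim.
\end{proof}

\begin{prop}\label{extinct}
For large $J$, the flow becomes empty after finitely many surgeries.
\end{prop}

\begin{proof}
Choose non-integers $c_0<c_1<\dots<c_J$ with gaps at most $\gamma$ and $c_{J-1}<n<c_J$. We show by induction on $i$ that, as long as the flow exists,
\[
R\text{ lies in the interior of }\Omega_{c_i}\text{ wherever }S\geq\sigma_i .
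\]
We know this for $i=0$. For $i\geq1$ it holds initially. Surgeries preserve it: by \eqref{range}, those of level at most $i$ do not affect $\{S\geq\sigma_i\}$, and for those of higher level we apply 2.) of Proposition \ref{surgery}. So consider a first failure during the smooth flow. By Lemma \ref{step}, it occurs at a point with $S>\sigma_i$. For $i=J$ this is impossible by continuity. For $i<J$ it contradicts Lemma \ref{touch}, because $c_i$ is not an integer.

The case $i=J$ says that $S<\sigma_J$ at all times. So the curvature is bounded, and the flow always exists until the next surgery time. On the other hand, $\min S$ does not decrease at surgeries, and $\frac d{dt}\min S\geq\frac2n(\min S)^2$ in between. Hence the orbifold is empty after a finite time. All surgery times are multiples of $1/\sigma_J$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem A]
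Proposition \ref{extinct} and 1.) of Proposition \ref{surgery} show that (i) implies (ii).

For the converse, let $\mathcal C=\{S>(n-2)N(W)\}$. This is an open, convex, $O(n)$-invariant cone. By \eqref{cyl}, it contains $R_m$ for $m>n/2$, since $m(m-1)>(n-2)mk/n$. We use Hoelzel's theorem \cite[Theorem 2.1]{Ho}, which states the following for such a cone containing $R_{n-i}$. Let $\Sigma^{i-1}$ be a closed submanifold of a manifold with curvature in $\mathcal C$. Prescribe a metric on $\Sigma$, and a metric and a compatible connection on its normal bundle. Then, for all small $r$, one can change the metric near $\Sigma$ to obtain a metric on the complement of $\Sigma$ that has curvature in $\mathcal C$ and a cylindrical end. The cross-section of the end is the normal sphere bundle of radius $r$ with its connection metric. The construction is local near $\Sigma$ and, as explained in \cite{Ho}, can be done equivariantly.

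A handle of index $0$ adds a component $S^n/\Gamma$ to the boundary. For a handle of index $0<i<n/2$, apply the theorem $\Gamma$-equivariantly to $S^{i-1}$ inside the attaching region $S^{i-1}\times D^{n+1-i}$, and also to $S^{i-1}$ inside the round sphere $S^n$, with the same data. Glue the two ends and divide by $\Gamma$. This gives a metric with curvature in $\mathcal C$ on the new boundary. Induction on the number of handles proves (i).
\end{proof}

\begin{proof}[Proof of Corollary B]
We use a modified conformal Laplacian, as in \cite{Gu}. By H\"older's inequality and $N(W)\le1.9|W|$, the operator
\[
\mathcal L=-\tfrac{4(n-1)}{n-2}\Delta+S-(n-2)N(W)
\]
is positive. Its first eigenfunction is positive and of class $C^2$. A smooth approximation $f>0$ of it satisfies $\mathcal Lf>0$. Since $\mathcal L$ is conformally covariant, the metric $f^{4/(n-2)}g$ satisfies (i).
\end{proof}

\begin{proof}[Proof of Corollary C]
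Let $M=\partial H$, where all handles of $H$ have index at most $j<n/2$. Then $H^p(H;\mathbb Q)=0$ for $p\geq n/2$. Dually, $H$ arises from $M\times[0,1]$ by attaching handles of index at least $n+1-j$. So $H^p(H;\mathbb Q)\to H^p(M;\mathbb Q)$ is onto for $p\le n/2$. The Pontryagin classes of $M$ are the restrictions of those of $H$. Hence the whole subalgebra comes from $H$, and it vanishes in degrees $\geq n/2$.
\end{proof}

\end{document}
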